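# K-semistable fibres and finite-time collapse of the Kähler–Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose the Kähler–Ricci flow on a compact Kähler manifold collapses a Fano fibration in finite time. We show that at any K-semistable fibre, smooth or singular, over a smooth point of the base, every blow-up limit is the product of flat space with the K-polystable degeneration of that fibre. The flow is Type I near the fibre exactly when this degeneration is smooth. Neither local triviality nor projectivity is assumed. This proves a conjecture of Jian and Song. The main step is an inversion of adjunction for Perelman's entropy.

## 1. Introduction

Let $\partial_t\omega=-\mathrm{Ric}\,\omega$ be a maximal Kähler–Ricci flow on a compact Kähler manifold $X^n$, defined for $0\le t<T<\infty$. Assume
$$[\omega(0)]-2\pi T c_1(X)=\Phi^*[\eta],$$
where $\Phi:X\to Y$ is a holomorphic surjection with connected fibres onto a normal Kähler space $(Y,\eta)$ of dimension $0<m<n$. Put $r=n-m$. Let $F_y$ be the scheme-theoretic fibre, and let $Y^\circ\subset Y_{\rm reg}$ be the set of regular values. For $y\in Y^\circ$, the fibre is a Fano manifold, and we put $V=(-K_{F_y})^r/r!$.

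### Previous results

- Jian–Song [JS1] treat Zariski locally trivial Fano bundles between projective manifolds. They prove that tangent flows split off $\mathbb C^m$, and that the flow is Type I for $\mathbb P^1$-bundles. Their Conjecture 1.1 asserts that for every smooth fibration with K-polystable fibres, the flow is Type I with tangent flows $\mathbb C^m\times F_q$.
- In [JS2] they prove this for Zariski locally trivial bundles with Kähler–Einstein fibre. They also announce an extension to such bundles with other fibres. Both papers use the estimate of Fu–Zhang [FZ], which requires a local product structure.
- On surfaces, collapsing singularities are always Type I [XZ, CCHZ].
- In general, the scalar curvature and the fibre diameters obey Type I bounds [JS3, JS4], and tangent flows are klt Fano fibrations [HZ]. Uniqueness of the tangent shrinker is part of [JS4, Conjecture 1.3].

### New results

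Each $y\in Y$ determines a conjugate heat flow $\mu^y$ based at time $T$ (Lemma 5). Let $\Theta(y)$ be its limiting Nash entropy. A *blow-up at $q$* is an $\mathbb F$-limit of the flows $\tau_i^{-1}g(T+\tau_it)$, with measures $\mu^{y_i}$, where $\tau_i\to0$ and $y_i\to q$. It is a *tangent flow* if $y_i=q$.

A $\mathbb Q$-Fano variety is a normal projective klt variety with $-K$ ample. If it is K-semistable, it has a unique K-polystable special degeneration [LWX]. That degeneration has a Kähler–Einstein metric [LXZ], unique up to automorphisms [BBEGZ].

**Theorem 1.** *Let $q$ be a smooth point of $Y$ such that $F_q$ is a K-semistable $\mathbb Q$-Fano variety of dimension $r$. Let $F_q^{\rm ps}$ be its K-polystable degeneration.*

(a) *Every blow-up at $q$ is holomorphically isometric to $(\mathbb C^m\times F_q^{\rm ps},\,g_{\rm E}+(-t)g_{\rm KE})_{t<0}$.*

(b) *A bound $|\mathrm{Rm}|\le C/(T-t)$ holds over a neighbourhood of $q$ if and only if $F_q^{\rm ps}$ is smooth.*

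(c) *In that case $(F_y,\omega(t)/(T-t))$ converges smoothly, modulo diffeomorphisms, to $(F_q^{\rm ps},\omega_{\rm KE})$ as $(y,t)\to(q,T)$.*

The hypothesis concerns only one fibre. Compactness of $Y$ gives:

**Corollary 2.** *Conjecture 1.1 of [JS1] is true.*

Section 2 defines soliton Fano varieties $Z$, their entropy $\mathcal N(Z)$, and degenerations.

**Theorem 3.** (a) *$\Theta$ is lower semicontinuous, and $\Theta\le\log V-r$ on $Y$.*

(b) *Suppose $Y$ is smooth at $q$ and $F_q$ is an $r$-dimensional $\mathbb Q$-Fano variety that degenerates to a soliton Fano variety $Z$. Then $\Theta(q)\ge\mathcal N(Z)$.*

(c) *For $q\in Y^\circ$, we have $\Theta(q)=\log V-r$ if and only if $F_q$ is K-semistable.*

The next theorem needs no stability assumption. It contains the splitting theorem of [JS1].

**Theorem 4.** *Suppose $\Theta$ is continuous at $q$. Then every blow-up at $q$ is a shrinker $\mathbb C^m\times Z$, where $Z$ is a compact soliton Fano variety of volume $V$ and entropy $\Theta(q)$. For a tangent flow at $q\in Y^\circ$, the fibre $F_q$ degenerates to $Z$.*

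*The continuity points form a dense $G_\delta$ set. They include every $q\in Y^\circ$ near which all fibres are biholomorphic.*

For K-unstable fibres we do not prove that $Z$ is unique, and we claim no splitting at discontinuities of $\Theta$.

**Example.** Let $X\subset\mathbb P^1\times\mathbb P^3$ be a general divisor of bidegree $(1,3)$. Start from any Kähler metric in $2\pi(aH_1+bH_2)$, where $H_1,H_2$ are the hyperplane classes and $a>b>0$. Then $T=b$, and $\Phi$ is a Lefschetz pencil of cubic surfaces. Smooth and one-nodal cubics are K-polystable [OSS]. Hence the tangent flow at every $q$ is $\mathbb C\times F_q$. The flow is Type I near each smooth fibre and Type II near each nodal fibre.

**Method and credit.** To prove Theorem 3(b), we measure the decay of pluri-anticanonical sections in norms defined by the conjugate heat kernel. Hallgren–Zhang [HZ] use this Hermitian metric, together with Perelman's Harnack inequality, on limit shrinkers. Lemma 7 is a quantized form of the H-functional inequality of Dervan–Székelyhidi [DSz], in the spirit of K. Zhang [Zh]. Section 4 uses the grafting method of Donaldson–Sun [DS]. Section 5 uses the Hessian dissipation of [JS1] and the principle that two soliton centres force a splitting [Ba3]. We rely on the recent preprints [JS1, JS3, JS4, HZ] through the statements recorded in Section 2.

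## 2. Preliminaries

### 2.1. Conventions

For a Kähler form $\omega$ in dimension $d$, put
$$g=2\omega(\cdot,J\cdot),\qquad dv=\frac{\omega^d}{(2\pi)^d\,d!}.$$
The Laplacian and scalar curvature of $g$ are $\Delta=\mathrm{tr}_\omega i\partial\bar\partial$ and $R=\mathrm{tr}_\omega\mathrm{Ric}\,\omega$. On $\mathbb C^l$ we use $\omega=i\sum dz_j\wedge d\bar z_j$, so $dv=\pi^{-l}d\mathrm{Leb}$. We write $\omega_\tau=\omega(T-\tau)/\tau$ for $0<\tau\le T/4$, with associated $g_\tau$, $d_\tau$ and $v_\tau$.

A volume form $\mu$ is a Hermitian metric on $-K$. For a section $\sigma$ of $-kK$, the expression $|\sigma|^2\mu^k$ is a function and $|\sigma|^{-2/k}$ is a volume form. The curvature of $e^{-f}dv$ is $\mathrm{Ric}\,\omega+i\partial\bar\partial f$.

A *soliton Fano variety* is a $\mathbb Q$-Fano variety $Z$ with the following data on $Z_{\rm reg}$: a Kähler form $\omega$ that has bounded local potentials on $Z$, and a bounded smooth function $f$ with $\mathrm{Ric}+\nabla^2f=g/2$ and $\int e^{-f}dv=1$.

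Pluriharmonic functions extend across $\mathrm{Sing}\,Z$. Hence $e^{-f}dv$ is a bounded psh metric on $-K_Z$ with curvature $\omega$. In dimension $r$ it follows that $v(Z)=(-K_Z)^r/r!\in\mathbb Q$. By Jensen's inequality,
$$\mathcal N(Z):=\int fe^{-f}dv-r\le\log v(Z)-r,\tag{1}$$
with equality exactly when $f$ is constant. In that case $Z$ is Kähler–Einstein, hence K-polystable [Be].

We say that $F$ *degenerates to* $Z$ if there is a flat projective $\mathbb Q$-Gorenstein family over a disc with central fibre $Z$ and all other fibres isomorphic to $F$.

### 2.2. Heat kernels

By [JS3] and [JS4, Theorem 1.1 and Proposition 2.1],
$$|R_{g_\tau}|\le C,\qquad \mathrm{diam}_{d_\tau}F_y\le C,\qquad \Phi^*\eta\le C\tau\,\omega_\tau.\tag{2}$$
The metrics $g_\tau$ satisfy a uniform Sobolev inequality and are noncollapsed at unit scale [JS4, §2]. The cohomology class gives $v_\tau(X)\le C\tau^{-m}$. The conjugate heat kernel measures satisfy [JS4, Lemma 4.1]
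$$\int d_{g(t)}(x,\cdot)^2\,d\nu_{x,t';t}\le C(t'-t).\tag{3}$$

**Lemma 5.** *As $\Phi(x')\to y$ and $t'\to T$, the measures $\nu_{x',t';T-\tau}$ converge smoothly to a conjugate heat flow $\mu^y_\tau=e^{-f^y_\tau}dv_\tau$, which depends continuously on $y$. There is $C_0$ such that, for all $y$, $\tau$ and $x\in F_y$,*
$$C_0^{-1}d_\tau(x,\cdot)^2-C_0\le f^y_\tau\le C_0\,d_\tau(x,\cdot)^2+C_0.\tag{4}$$

*Proof.* Subsequential limits exist by parabolic regularity. By (2) and (3), each has second moment at most $C(T-t)$ about any $x\in F_y$. The $W_1$-distance between two such limits therefore tends to zero as $t\to T$. It is nondecreasing in $t$ [Ba1, Lemma 2.7], so the limits coincide. Uniqueness gives continuity in $y$.

The left inequality in (4) is Bamler's Gaussian upper bound about an $H_{2n}$-centre [Ba1, Theorem 7.2]. That centre is at bounded $d_\tau$-distance from $x$.

For the right inequality, apply the Gaussian lower bound under bounded scalar curvature [BZ, Theorem 1.4]. It says that $\nu_{x',T-\tau/2;T-\tau}$ has $v_\tau$-density at least $C^{-1}\exp(-Cd_\tau(x',\cdot)^2)$. The reproduction formula and (3) give $\int d_\tau(x,x')\,d\mu^y_{\tau/2}(x')\le C$. So half the mass of $\mu^y_{\tau/2}$ lies at bounded $d_\tau$-distance from $x$. Integrate the lower bound over that half. ∎

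By (2) and (4), we have the following.

> **(∗)** If $f^y_\tau(x')\le A$, then $d_\tau(x',F_y)\le C(A)$, the point $\Phi(x')$ is within $C(A)\sqrt\tau$ of $y$, and $f^y_\tau\le C(A)$ on the whole fibre through $x'$.

The Nash entropy $\mathcal N(y,\tau)=\int f^y_\tau d\mu^y_\tau-n$ is bounded, continuous, and nonincreasing in $\tau$. Thus $\Theta(y)=\sup_\tau\mathcal N(y,\tau)$ is lower semicontinuous.

### 2.3. Limits

Call a sequence $(y_i,\tau_i)$ with $\tau_i\to0$ *self-similar* if $\mathcal N(y_i,a\tau_i)$ has a limit $\Theta_*$ independent of $a>0$. This holds when $y_i$ is constant. By Perelman's monotonicity formula, along such a sequence the rescaled soliton tensor tends to zero in $L^2(d\mu^{y_i}dt)$ on compact time intervals.

Approximate $\mu^{y_i}$ by point kernels. Then [Ba2], [Ba3] and [HZ, Theorems A and B, §2.3] show that a subsequence converges to a shrinking soliton. Its time $-1$ slice $(M,\omega,f)$ has the following properties.

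- **(L1)** $M$ is a normal klt variety, projective over an affine variety, with $-K_M$ relatively ample. It is the metric completion of $M_{\rm reg}$. Its metric and analytic topologies agree, as do its regular loci. The form $\omega$ is a Kähler current with bounded local potentials. The function $f$ is locally Lipschitz and proper.
- **(L2)** On $M_{\rm reg}$ we have $\mathrm{Ric}+\nabla^2f=g/2$ and $f-R-|\nabla f|^2=\Theta_*$. Also $\int e^{-f}dv=1$ and $\int fe^{-f}dv-n=\Theta_*$.
- **(L3)** The metrics, complex structures and potentials converge smoothly on compact subsets of the regular spacetime, through embeddings $\psi_i$.

We also use the product theorem [JS1, Theorem 3.3].

- **(L4)** A holomorphic map $M_{\rm reg}\to\mathbb C^l$ with parallel differential of rank $l$ gives a holomorphic isometry $M=\mathbb C^l\times Z$. The map is an affine isomorphism of the first factor, and $f=|z|^2+f_Z$. The space $Z$ is normal and klt with bounded local potentials, and $f_Z$ is proper.

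(The map in (L4) is Lipschitz, so it extends to $M$, as that theorem requires.) If $f_Z$ is bounded above, then $Z$ is compact. By (L1) it is then a soliton Fano variety, and $\mathcal N(Z)=\Theta_*$.

Write $f_i=f^{y_i}_{\tau_i}$. For compact $K\subset M_{\rm reg}$,
$$\limsup_i\, v_{\tau_i}\big(\{f_i\le A\}\setminus\psi_i(K)\big)\le e^A\int_{M\setminus K}e^{-f}dv.\tag{5}$$
The right side is arbitrarily small when $K$ is large.

### 2.4. Extension

**Lemma 6.** *Let $\mathcal W$ be a normal $\mathbb Q$-Gorenstein space, flat and projective with connected fibres over $D\times\{|\zeta|<\rho\}$, where $D$ is a polydisc or a point. Suppose $\mathcal W_0=\{\zeta=0\}$ is normal. Let $e^{-\Psi}$ be a psh metric on $-K_{\mathcal W}$, viewed as a volume form on each $\mathcal W_\zeta$, and integrable on $\mathcal W_0$. Then there is a holomorphic function $H(z,\zeta)$ with $H(z,0)=1$ and*
$$\int_{|\zeta|<\rho}\int_{\mathcal W_\zeta}|H|^2e^{-\Psi}\le\pi\rho^2\int_{\mathcal W_0}e^{-\Psi}.$$

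*Proof.* Remove a relatively ample divisor that contains the singularities of $\mathcal W$ and of $\mathcal W_0$, but does not contain $\mathcal W_0$. The complement is a Stein manifold. There, the Ohsawa–Takegoshi theorem with optimal constant [GZ] extends the section $1$ of $K+(-K)$ with the stated bound. Since $\Psi$ is locally bounded above, the extension is locally $L^2$ on $\mathcal W_{\rm reg}$. It therefore extends holomorphically to $\mathcal W$, and it descends to the base. ∎

## 3. Inversion of adjunction for the entropy

This section proves Theorem 3(b).

### 3.1. An inequality on the fibre

**Lemma 7.** *Suppose a $\mathbb Q$-Fano variety $F^r$ degenerates to a soliton Fano variety $Z$. Let $L,\varepsilon>0$. For every sufficiently large and divisible $k$, there are an inner product on $H^0(F,-kK_F)$ and a constant $C$ such that*
$$\log\int_F\Big(\sum_ie^{kux_i}|e_i|^2\Big)^{-1/k}\le C+u\Big(k^{-r}\sum_ie^{-x_i}-1-r-\mathcal N(Z)+\varepsilon\Big)$$
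*for all orthonormal bases $(e_i)$, all $x_i\in[-L,L]$ and all $u\ge0$.*

*Proof.* On $Z$ put $\mu=e^{-f}dv$. Take a basis $e_1,\dots,e_N$ of $H^0(Z,-kK_Z)$ that is orthonormal for $\int|e|^2\mu^{k+1}$. Set
$$\beta_k=k^{-r}\sum|e_i|^2\mu^{k+1},\qquad \nu_k=\Big(\sum|e_i|^2\Big)^{-1/k}.$$
Hörmander's estimate holds on the quasi-projective manifold $Z_{\rm reg}$, so the peak section argument [Ti] gives $\beta_k/dv\to1$ pointwise there. The total masses converge by Riemann–Roch. Hence $\beta_k\to dv$ in total variation.

The $\omega$-psh functions $u_k=k^{-1}\log\sum|e_i|^2\mu^k$ tend to $0$ pointwise on $Z_{\rm reg}$, hence in $L^1$. On a resolution, the Demailly–Kollár theorem [DK, Theorem 0.2] gives $e^{-u_k}\to1$ in every $L^p$, $p<\infty$. Since $Z$ is klt, $\mu$ has an $L^{1+\delta}$ density there. So $\nu_k=e^{-u_k}\mu\to\mu$ in total variation.

Fix a large $k$. Extend the $e_i$ to the degenerating family, and use them to embed it in $\mathbb P^{N-1}\times\{|\zeta|<\rho\}$. Let $I(\zeta)$ be the mass of $(\sum|e_i|^2)^{-1/k}$ on the fibre over $\zeta$. Lemma 6 and the sub-mean value inequality for $|H|^2$ give arbitrarily small $\zeta\neq0$ with $I(\zeta)\le I(0)$. Along such $\zeta$, the measures converge smoothly near $Z_{\rm reg}$ and have no excess mass. They therefore converge weakly to $\nu_k$.

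Identify $F$ with one such fibre, and declare the $e_i$ orthonormal. Let $\nu$ be the measure $(\sum|e_i|^2)^{-1/k}$ on $F$, normalized to mass one. For any orthonormal basis put $b_i=|e_i|^2/\sum_j|e_j|^2$. The functions $\sum x_ib_i$ form a compact family on $\mathbb P^{N-1}$, bounded by $L$. Taking first $k$ large and then $\zeta$ small, we get, uniformly over this family,
$$-\int_F\sum x_ib_i\,d\nu\le-\int_Z\sum x_ib_i\,e^{-f}d\beta_k+\frac\varepsilon2.$$
Now use $-x\le e^{f-x}-1-f$ and $\int b_i\,d\beta_k=k^{-r}$. For large $k$, the right side is at most $k^{-r}\sum e^{-x_i}-1-r-\mathcal N(Z)+\varepsilon$.

By Berndtsson's theorem [Bo], [BBEGZ, Appendix C], the left side of the lemma is concave in $u$. Its value at $u=0$ is independent of the basis, and its derivative there is $-\int\sum x_ib_i\,d\nu$. ∎

### 3.2. A Weyl bound along the flow

Let $q$ be as in Theorem 3(b), and write $F=F_q$, $\Theta=\Theta(q)$, $\mu=\mu^q_\tau$, $f=f^q_\tau$. Choose coordinates $w$ centred at $q$ so that $\Phi$ is flat near the closure of the unit polydisc $U$. Put $X_U=\Phi^{-1}(U)$.

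Let $s=-\log\tau$, and let $P=|\nabla f|^2-\Delta f$, computed in $g_\tau$. The conjugate heat equation reads
$$\partial_s\mu=-P\mu.\tag{6}$$
Perelman's Harnack inequality [Pe] is $2\Delta f-|\nabla f|^2+R+f\le2n$. It gives
$$2P\ge R+f-2n,\qquad R+\Delta f\le P-f+2n.\tag{7}$$
In particular $P\ge-C_1$ for a constant $C_1>0$.

**Lemma 8.** *Let $\Lambda,A,\varepsilon>0$ and $\varphi(x)=(e^{-x}-e^{-\Lambda})_+$. There are $k_0,s_0$ such that the following holds for $k\ge k_0$ and $s\ge s_0$. Let $(\sigma_a)$ be at most $Ak^n$ holomorphic sections of $-kK_X$ near $\overline{X_U}$, whose Gram matrix for $\int_{X_U}|\sigma|^2\mu^{k+1}$ is at most the identity. Put*
$$\theta_a=\Lambda+\int_{X_U}(P-\Lambda)|\sigma_a|^2\mu^{k+1}.$$
*Then $\sum_a\varphi(\theta_a)\le(1+\varepsilon)e^{\Theta+n}k^n$.*

*Proof.* Discard the sections with $\theta_a\ge\Lambda$, and put $\beta=\sum|\sigma_a|^2\mu^{k+1}$. The function $\varphi$ is convex and $\varphi(\Lambda)=0$. So Jensen's inequality gives $\sum\varphi(\theta_a)\le\int\varphi(P)\,d\beta$.

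Suppose the lemma fails along $k_i,s_i\to\infty$. Pass to a tangent flow $M$, and let $K\subset M_{\rm reg}$ be compact. We omit the index on $k$.

*The regular part.* Near $\psi_i(K)$, the curvature of $\mu$ converges smoothly to $\omega$. At each point choose holomorphic coordinates and a frame in which the weight of $\mu$ is a Hermitian form plus $O(|z|^3)$. The sub-mean value inequality at radius $k^{-1/2}\log k$ gives $\beta\le(1+o(1))k^ndv$ on $\psi_i(K)$. By (L2), $P$ converges there to $f-\Theta-n$. Hence
$$\limsup k^{-n}\int_{\psi_i(K)}\varphi(P)\,d\beta\le\int_Me^{\Theta+n-f}dv=e^{\Theta+n}.$$

*The remainder.* Let $G=\{P<\Lambda\}\setminus\psi_i(K)$. Since $\varphi(P)$ is bounded, it suffices to make $k^{-n}\beta(G)$ small. By (7), $f\le C$ on $G$. So $v(G)$ is small by (5), and $\Phi(G)$ shrinks to $q$ by (∗).

Let $\chi$ be a fixed cutoff on $U$ that equals one near $q$. Give $-kK_X$ the metric $h$ defined by $|\sigma|_h^2dv=|\sigma|^2\mu^{k+1}$. By (7), the trace of its curvature is
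$$kR+(k+1)\Delta f\le(k+1)(P+C),$$
where we take $P+C\ge0$. The Bochner–Kodaira identity, (2), and $\theta_a<\Lambda$ give
$$\|\nabla(\chi\sigma_a)\|^2\le C+C(k+1)\int_{X_U}(P+C)|\sigma_a|^2\mu^{k+1}\le Ck.$$

Let $\mathcal H=\exp(-\delta k^{-1}\nabla^*\nabla)$ with $0<\delta<1$. The Sobolev inequality and Kato's heat kernel domination bound the squared Hilbert–Schmidt norm of $1_G\mathcal H$ by $C(k/\delta)^nv(G)$. Also $\|(1-\mathcal H)\sigma\|^2\le\delta k^{-1}\|\nabla\sigma\|^2$. The Gram matrix of the sections $\chi\sigma_a$ is at most the identity, so
$$\beta(G)\le2\|1_G\mathcal H\|_{\rm HS}^2+2\sum_a\|(1-\mathcal H)\chi\sigma_a\|^2\le Ck^n\big(\delta^{-n}v(G)+\delta\big).$$
Choosing $\delta$ small and then $K$ large gives a contradiction. ∎

### 3.3. Proof of Theorem 3(b)

**Step 1: parameters.** Fix $\varepsilon>0$. For positive integers $B$ and $k$, let $(c_\alpha)$ be the probability vector on $\mathcal A=\{0,\dots,Bk\}^m$ proportional to $e^{-|\alpha|/k}$. Then
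$$\sum_\alpha c_\alpha\alpha_j\le(e^{1/k}-1)^{-1}<k\qquad(1\le j\le m).\tag{8}$$
By comparison with Riemann integrals, we can fix $B$ so that for all large $k$,
$$\sum_\alpha c_\alpha\log(k^mc_\alpha)\le-m+\varepsilon,\qquad|\log(k^mc_\alpha)|\le mB+1.\tag{9}$$

Use $dw_1\wedge\dots\wedge dw_m$ to identify $K_X|_F$ with $K_F$. The bundle $-K_X$ is $\Phi$-ample. So for large $k$ we can fix a linear lift of $H^0(F,-kK_F)$ to sections near $\overline{X_U}$. Put
$$E=\bigoplus_{\alpha\in\mathcal A}w^\alpha H^0(F,-kK_F).$$
Then $\dim E\le Ak^n$ with $A$ independent of $k$. Fix $\Lambda>0$ with $Ae^{-\Lambda}\le\varepsilon e^{\Theta+n}$.

Now fix $k$ and $s_0$ so that Lemma 8 applies, and so that Lemma 7 applies with $L=\Lambda+C_1+mB+|\Theta|+n+2$. Choose positive integers $b_1,\dots,b_m$ for which the numbers $b\cdot\alpha$, $\alpha\in\mathcal A$, are distinct. Constants below may depend on all these choices, but not on $s$.

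**Step 2: decay rates.** Fix a Hermitian norm $\|\cdot\|_*$ on $E$ and define
$$\|\sigma\|_s^2=\int_{X_U}|\sigma|^2\mu^{k+1}+e^{-(k+1)\Lambda s}\|\sigma\|_*^2.$$
Fix $s\gg s_0$. Give the $\alpha$-th summand of $E$ the quotient norm modulo the summands with $b\cdot\alpha'>b\cdot\alpha$. Choose a basis $(e_{\alpha i})_i$ that is orthogonal for this norm and orthonormal for the inner product of Lemma 7. These bases depend on $s$, but they range over a compact set.

Order the vectors $w^\alpha e_{\alpha i}$ by $b\cdot\alpha$ and then by $i$. For $s'\in[s_0,s]$, let $\ell_{\alpha i}(s')$ be the squared $\|\cdot\|_{s'}$-distance from $w^\alpha e_{\alpha i}$ to the span of the later vectors. Let $(\sigma_{\alpha i}(s'))$ be the corresponding orthonormal Gram–Schmidt basis. By (6),
$$\frac{d}{ds'}\log\ell_{\alpha i}=-(k+1)\theta_{\alpha i},$$
with $\theta_{\alpha i}$ as in Lemma 8.

Let $x_{\alpha i}$ be the mean of $\theta_{\alpha i}$ over $[s_0,s]$, and put $u=(k+1)(s-s_0)/k$. Then
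$$\ell_{\alpha i}(s)=\ell_{\alpha i}(s_0)e^{-kux_{\alpha i}},\qquad C^{-1}\le\ell_{\alpha i}(s_0)\le C.$$
Also $\ell_{\alpha i}(s)\ge C^{-1}e^{-(k+1)\Lambda s}$. Thus $-C_1\le x_{\alpha i}\le\Lambda+1$ for large $s$. Lemma 8, convexity of $\varphi$, and the choice of $\Lambda$ give
$$\sum_{\alpha,i}e^{-x_{\alpha i}}\le(1+2\varepsilon)e^{\Theta+n}k^n.\tag{10}$$

Put
$$I_\alpha=\int_F\Big(\sum_i\ell_{\alpha i}(s)^{-1}|e_{\alpha i}|^2\Big)^{-1/k},\qquad d_\alpha=\log(k^mc_\alpha)+\Theta+n.$$
Lemma 7, applied to the numbers $x_{\alpha i}+d_\alpha$, gives
$$\log I_\alpha\le C+u\Big(d_\alpha+e^{-d_\alpha}k^{-r}\sum_ie^{-x_{\alpha i}}-1-r-\mathcal N(Z)+\varepsilon\Big).$$
Multiply by $c_\alpha$ and sum. By (9), (10) and $n=m+r$,
$$\sum_\alpha c_\alpha\log I_\alpha\le C+u\big(\Theta-\mathcal N(Z)+4\varepsilon\big).\tag{11}$$
It remains to bound the left side from below, independently of $s$.

**Step 3: deformation to the normal cone.** Write $\sigma_{\alpha i}=\sigma_{\alpha i}(s)$. By our choice of basis,
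$$\sigma_{\alpha i}=\ell_{\alpha i}(s)^{-1/2}w^\alpha e_{\alpha i}+(\text{terms with }b\cdot\alpha'>b\cdot\alpha).$$
Let $\mathbb D$ be the unit disc, and define
$$\mathcal W=\{(x,z,\zeta)\in X_U\times\mathbb D^m\times\mathbb D:\ w_j(\Phi(x))=\zeta^{b_j}z_j\}.$$
This is a base change of $\Phi$. It is a local complete intersection and is smooth outside $\mathrm{Sing}\,F\times\mathbb D^m\times\{0\}$, so it is normal and Gorenstein. Moreover $\mathcal W_0=F\times\mathbb D^m$.

Using $dw$ and $dz$, regard $\zeta^{-b\cdot\alpha}\sigma_{\alpha i}$ as a holomorphic section of $-kK_{\mathcal W}$. Set
$$e^{-\Psi}=\prod_\alpha\Big(\sum_i|\zeta^{-b\cdot\alpha}\sigma_{\alpha i}|^2\Big)^{-c_\alpha/k}.$$
On $\mathcal W_0$, the dependence on $z$ is the factor $\prod_\alpha|z^\alpha|^{-2c_\alpha/k}$, which is integrable by (8). Hölder's inequality on $F$ gives $\int_{\mathcal W_0}e^{-\Psi}\le C\prod I_\alpha^{c_\alpha}$.

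Let $H$ be given by Lemma 6. The circle action $(z_j,\zeta)\mapsto(e^{-ib_j\vartheta}z_j,e^{i\vartheta}\zeta)$ preserves the measure. After averaging we may assume that $H$ is invariant, and then $H(0,\zeta)=1$.

Choose $\zeta$ with $1/2<|\zeta|<1$ for which the slice integral is at most its mean over that annulus. Put $h(w)=H((\zeta^{-b_j}w_j)_j,\zeta)$ on $U'=\{|w_j|<2^{-b_j}\}$, and let $S=\sum|\sigma_{\alpha i}|^2$. Then
$$h(0)=1,\qquad \mathcal J:=\int_{X_{U'}}|h|^2S^{-1/k}\le C\prod_\alpha I_\alpha^{c_\alpha}.\tag{12}$$

**Step 4: a lower bound for $\mathcal J$.** We may assume $\mathcal J\le1$. Since $\|\sigma_{\alpha i}\|_*^2\le\tau^{-(k+1)\Lambda}$, the form $S^{-1/k}$ is at least $\tau^{2\Lambda}$ times a fixed volume form. Let $\chi$ be a fixed cutoff in $U'$ that equals one near $0$. Then $|h|+|dh|\le C\tau^{-\Lambda}$ on its support.

By (2), $\Delta_{g(t)}((\chi h)\circ\Phi)$ is bounded by $C\tau^{-\Lambda}$ for all $t$. It vanishes over a fixed neighbourhood of $q$. By (2) and (4), the complement of that neighbourhood has $\Phi_*\mu^q_{\tau'}$-measure at most $Ce^{-c/\tau'}$. Integrate the conjugate heat equation over $0<\tau'<\tau$. This gives
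$$\int\chi h\,d\mu^q_\tau=h(0)+O(\tau^{-\Lambda}e^{-c/\tau}).$$
So $\int_{X_{U'}}|h|\,d\mu\ge1/2$ for large $s$. By Hölder's inequality,
$$\frac14\le\int_{X_{U'}}|h|^{\frac{2k}{k+1}}d\mu\le\mathcal J^{\frac k{k+1}}\Big(\int_{X_U}S\mu^{k+1}\Big)^{\frac1{k+1}}\le\mathcal J^{\frac k{k+1}}(\dim E)^{\frac1{k+1}}.$$
Thus $\mathcal J\ge c>0$. By (12), the left side of (11) is bounded below. Let $s\to\infty$ and then $\varepsilon\to0$. We obtain $\Theta\ge\mathcal N(Z)$. ∎

## 4. From smooth convergence to algebraic convergence

Let $Z^r$ be a soliton Fano variety of volume $V$. Let $F_i$ be Fano manifolds with Kähler forms $\omega_i\in2\pi c_1(F_i)$, also of volume $V$. We say $F_i\to Z$ *regularly* if open sets exhausting $Z_{\rm reg}$ embed in $F_i$ so that $(\omega_i,J_i)\to(\omega,J)$ smoothly. Nothing is assumed about the rest of $F_i$.

**Lemma 9.** *Suppose $F_i\to Z$ regularly.*

(a) *If every $F_i$ is isomorphic to $F$, then $F$ degenerates to $Z$.*

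(b) *If $F_i=F_{y_i}$ with $y_i\to q$, where $q$ is as in Theorem 1, and $Z$ is Kähler–Einstein, then $Z\cong F_q^{\rm ps}$.*

*Proof.* **Step 1: the Ricci potentials converge.** Fix a small ball $\Omega\Subset Z_{\rm reg}$ with centre $p_0$. Define $u_i$ by $\mathrm{Ric}\,\omega_i+i\partial\bar\partial u_i=\omega_i$ and $u_i(p_0)=f(p_0)$. The forms $i\partial\bar\partial u_i$ converge smoothly on $Z_{\rm reg}$.

The singular set of $Z$ has codimension at least two. So any two regular points lie on a smooth connected complete-intersection curve contained in $Z_{\rm reg}$. In particular, pluriharmonic functions on $Z_{\rm reg}$ are constant.

We claim that for compact $K\subset Z_{\rm reg}$ and large $i$,
$$\sup_K|u_i|\le\sup_\Omega|u_i|+C_K.$$
It suffices to consider a sequence $p_i\to p\in K$. Take a curve as above through $p$ and $p_0$, and remove a small disc inside $\Omega\setminus\{p\}$. This leaves a bordered Riemann surface $\Sigma$ with boundary in $\Omega$.

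On a bordered surface, $\bar\partial$ has a bounded right inverse on any holomorphic bundle, even when we require vanishing at one point. The implicit function theorem therefore gives $J_i$-holomorphic maps $\gamma_i:\Sigma\to Z_{\rm reg}$ that converge in $C^1$ to the inclusion and satisfy $\gamma_i(p)=p_i$. The Laplacians of $u_i\circ\gamma_i$ are bounded, so the maximum principle proves the claim.

If $\sup_\Omega|u_i|$ were unbounded, then $u_i/\sup_\Omega|u_i|$ would subconverge to a nonconstant pluriharmonic function on $Z_{\rm reg}$. Hence the $u_i$ are locally bounded. Every limit differs from $f$ by a pluriharmonic function, so $u_i\to f$ smoothly.

**Step 2: embeddings.** Take $k$ large and divisible, and embed $Z\subset\mathbb P^{N-1}$ by a basis $(e_j)$ of $H^0(Z,-kK_Z)$. Its degree is $d=k^rr!\,V$.

Since $\omega$ has bounded potentials, the usual log-log cutoffs $\chi\in C_c^\infty(Z_{\rm reg})$ exhaust $Z_{\rm reg}$ and satisfy $\int|\nabla\chi|^2dv\to0$. Transplant $\chi e_j$ to $F_i$. The metric $\mu_i=e^{-u_i}dv$ has curvature $\omega_i$. So Hörmander's estimate applies with a uniform constant in the norm $\int|\cdot|^2\mu_i^{k+1}$. By Step 1 and a diagonal argument, we obtain holomorphic sections $e_{j,i}$ of $-kK_{F_i}$ that converge smoothly to $e_j$ on $Z_{\rm reg}$.

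Let $\iota_i:F_i\dashrightarrow\mathbb P^{N-1}$ be the resulting maps. The degree of the cycle $(\iota_i)_*[F_i]$ is an integer at most $d$. It is strictly less than $d$ if there is a base point, because Seshadri constants of ample bundles are positive. Smooth convergence shows that its lower limit is at least $d$.

So for large $i$, the map $\iota_i$ is a finite morphism. The cycles $(\iota_i)_*[F_i]$ converge to $[Z]$, since every limit has degree $d$ and contains $Z$. As $[Z]$ has multiplicity one, $\iota_i$ is birational onto its image.

The images form a bounded family, so they subconverge in a Hilbert scheme to a subscheme $Z_\infty$. By curve selection, $Z_\infty$ is a flat limit of integral varieties over a smooth curve. It is generically reduced, and its reduction $Z$ is normal. Hironaka's lemma [Ha, III.9.12] gives $Z_\infty=Z$. Normality is open in flat families, so $\iota_i(F_i)$ is normal for large $i$, and $\iota_i$ is an embedding. Flatness and Kawamata–Viehweg vanishing give $h^0(F_i,-kK_{F_i})=N$, so the linear system is complete.

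**Step 3: conclusion.** In case (a), $[Z]$ lies in the closure of the $\mathrm{PGL}_N$-orbit of $[F]$. Curve selection gives the required family. Its total space is normal. It is $\mathbb Q$-Gorenstein because the relation $\mathcal O(1)\sim-kK$ extends across the reduced irreducible central fibre.

In case (b), a local frame of $\Phi_*\mathcal O(-kK_X)$ gives other embeddings of $F_{y_i}$, which converge to $F_q$. Thus $([F_q],[Z])$ lies in the closure of the constructible set of pairs of projectively equivalent, $k$-anticanonically embedded Fano manifolds.

Curve selection and a finite base change give two $\mathbb Q$-Gorenstein Fano families over a pointed smooth curve. They are isomorphic away from the marked point, and their central fibres are $F_q$ and $Z$. Both central fibres are K-semistable. By Blum–Xu [BX, Theorem 1.1], they have the same K-polystable degeneration. Since $Z$ is K-polystable, $Z\cong F_q^{\rm ps}$. ∎

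## 5. Splitting

### 5.1. A dense set of good points

Call $y\in Y^\circ$ *good* if every tangent flow at $y$ has the form $\mathbb C^m\times Z$, where $f_Z\le C_0$, $v(Z)=V$, and $F_y$ degenerates to $Z$.

**Lemma 10.** *Good points are dense in $Y$.*

*Proof.* Let $B\Subset B'\Subset Y^\circ$ be balls in a chart $w$, and let $\chi$ be a cutoff in $B'$ equal to one near $\overline B$. Let $Q$ be the Gram matrix of the forms $\partial(w_j\circ\Phi)$ for $\omega(T-\tau)$. By (2), $Q\le C$. For $W=\tau^{-1/2}(w-w(y))\circ\Phi$ and a test function $\phi$, the coarea formula gives
$$\int\phi(W)\det Q\,dv_\tau=V\int_{\mathbb C^m}\phi\,dv.\tag{13}$$

In particular $\int_{\Phi^{-1}(B)}\det Q\,dv_\tau\ge c\tau^{-m}$. By noncollapsing and $v_\tau(X)\le C\tau^{-m}$, the set $\Phi^{-1}(B)$ is covered by $C\tau^{-m}$ unit $d_\tau$-balls centred in it. One of them contributes at least a fixed positive amount to the integral. Let its centre lie over $y_\tau\in B$, and put $G(y,\tau)=\int\chi^2Q\,d\mu^y_\tau$. By (4) and $Q\le C$, we have $G(y_\tau,\tau)\ge c\,\mathrm{Id}$.

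For a unit linear form $\lambda$ in $w\circ\Phi$, the Bochner formula reads $(\partial_t-\Delta)|\partial\lambda|^2=-|\nabla\partial\lambda|^2$. With (2), this gives, in the unrescaled metric,
$$\frac d{dt}\int\chi^2|\partial\lambda|^2d\mu^y\le C-\frac12\int\chi^2|\nabla\partial\lambda|^2d\mu^y.\tag{14}$$
Hence $G(y_\tau,\tau')\ge(c-C\tau')\mathrm{Id}$ for $\tau'>\tau$. Let $y\in\overline B$ be a limit point of $y_\tau$ as $\tau\to0$. Then $G(y,\tau')\ge(c-C\tau')\mathrm{Id}$ for all $\tau'$. We show that $y$ is good.

Take a tangent flow $M$ at $y$. The maps $W_i=\tau_i^{-1/2}(w-w(y))\circ\Phi$ have bounded differential and vanish on $F_y$. By (∗), they subconverge smoothly on the regular spacetime to a holomorphic map $W_\infty$.

The last term of (14) is integrable in time. Its integral over $[T-2\tau_i,T)$ therefore tends to zero, and after rescaling this shows $\nabla dW_\infty=0$. The constant Gram matrix of $W_\infty$ equals $\lim G(y,\tau_i)$, which is positive definite. So (L4) gives $M=\mathbb C^m\times Z$.

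By the implicit function theorem, $F_y=W_i^{-1}(0)$ converges smoothly on $M_{\rm reg}$ to a slice $\{z_0\}\times Z_{\rm reg}$. Since $f_i\le C_0$ on $F_y$, we get $f_Z\le C_0$.

Let $\phi$ have compact support. For large $i$, every level of $W_i$ over $\mathrm{supp}\,\phi$ meets the image of one fixed compact subset of $M_{\rm reg}$. By (∗), these levels lie in $\{f_i\le C\}$. So (5) and $Q\le C$ allow us to pass to the limit in (13), which gives $v(Z)=V$. Lemma 9(a) finishes the proof. ∎

**Proof of Theorem 3(a).** By (1), $\Theta\le\log V-r$ at good points. Lower semicontinuity extends this to $Y$. ∎

### 5.2. Proof of Theorem 4

Let $\Theta$ be continuous at $q$. For $\tau\le\tau_0$ we have $\mathcal N(y,\tau_0)\le\mathcal N(y,\tau)\le\Theta(y)$. Hence $\mathcal N(y,\tau)\to\Theta(q)$ as $(y,\tau)\to(q,0)$. Every sequence $(y_i,\tau_i)\to(q,0)$ is therefore self-similar. Let $M$ be a limit.

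A parallel vector field $\xi$ on $M_{\rm reg}$ is the gradient of $2\langle\nabla f,\xi\rangle$, and $J\xi$ is also parallel. So (L4) gives $M=\mathbb C^l\times Z$, with $l\ge0$, such that every parallel field is tangent to $\mathbb C^l$.

**Step 1: $Z$ is compact.** Let $p=(z_p,p')\in M_{\rm reg}$, let $x_i\to p$, and put $y_i'=\Phi(x_i)$. By (∗), $y_i'\to q$, so $(y_i',\tau_i)$ is also self-similar.

By (4) and parabolic regularity, the rescaled densities of $\mu^{y_i'}$ subconverge smoothly on the regular spacetime. At time $-1$ the limit is a positive function $e^{-\tilde f}$. Self-similarity, (4) and Fatou's lemma give
$$\mathrm{Ric}+\nabla^2\tilde f=g/2,\qquad\tilde f(p)\le C_0,\qquad\int e^{-\tilde f}dv\le1.$$
Thus $\tilde f-f$ has parallel gradient, so it is affine in $z$. It follows that $\tilde f=|z-z_0|^2+f_Z+c$ with $c\ge0$. Therefore $f_Z(p')\le C_0$. As $p$ was arbitrary, $Z$ is a compact soliton Fano variety.

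**Step 2: limits of fibres.** Choose $x_i\to p$ with $y_i'\in Y^\circ$. The fibres $F_{y_i'}$ have volume $V$. Apply Bishop's compactness theorem in converging holomorphic coordinates. The fibres subconverge in $M_{\rm reg}$ to an effective $r$-cycle $\Gamma$ that passes through $p$ and has $v(\Gamma)\le V$.

By (∗), $f$ is bounded on $\Gamma$, so $z$ is bounded there. The projection $\mathrm{supp}\,\Gamma\to Z_{\rm reg}$ is therefore proper. Its fibres are compact analytic subsets of $\mathbb C^l$, hence finite. Thus $r\le\dim Z$, that is, $l\le m$.

If $l=m$, this projection is a finite branched cover. The symmetric functions of each coordinate $z_j$ over its sheets are bounded holomorphic functions on $Z_{\rm reg}$, hence constant. So $\Gamma$ is then a sum of slices $\{z\}\times Z_{\rm reg}$.

**Step 3: $l=m$ and $v(Z)=V$.** Define
$$\Xi(x)=\sum_{j=0}^{m+1}(-1)^{m+1-j}\binom{m+1}j(C_0+j-x)_+,\qquad D(y,\tau)=\int_X\Xi(f^y_\tau)\,dv_\tau.$$
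The function $D$ is bounded and continuous. By (5), $D(y_i,\tau_i)\to\int_M\Xi(f)\,dv$. For $A\ge C_0$,
$$\int_M(A-f)_+\,dv=\int_Z\frac{(A-f_Z)^{l+1}}{(l+1)!}\,dv.$$
Take the $(m+1)$-st finite difference in $A$. It shows that $\int_M\Xi(f)\,dv$ equals $0$ if $l<m$, and equals $v(Z)$ if $l=m$.

Consequently every cluster value of $D$ at $(q,0)$ is rational. The cluster set is an interval, because $Y$ is locally connected. So it is a single point.

At a good point $y$, the same computation gives $D(y,\tau)\to V$ as $\tau\to0$. Good points accumulate at $q$, so the unique cluster value is $V$. This proves $l=m$ and $v(Z)=V$.

Since $v(\Gamma)\le V$, the cycle $\Gamma$ is a single slice with multiplicity one. Near each of its points, $F_{y_i'}$ is then a branched cover of degree one over the slice, hence a holomorphic graph. Therefore
$$F_{y_i'}\to Z\quad\text{regularly.}\tag{15}$$

**Step 4: if $q\in Y^\circ$, we may take $y_i'=y_i$.** Join $x_i$ to $F_{y_i}$ by a path of bounded $g_{\tau_i}$-length. By (2) and (4), all fibres meeting this path lie in $\{f_i\le C\}$. For a large fixed ball $B\subset\mathbb C^m$, they therefore miss $\psi_i(\partial B\times\{p'\})$.

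Consider the map $\Phi\circ\psi_i(\cdot,p')$ from $\overline B$ to a chart at $q$. By Step 3 it has degree $\pm1$ over $y_i'$. It has the same degree over $y_i$, since the projected path avoids the image of $\partial B$. So $F_{y_i}$ meets $\psi_i(\overline B\times\{p'\})$. After passing to a subsequence, we can repeat Step 2 with $x_i\in F_{y_i}$. For a tangent flow, (15) and Lemma 9(a) show that $F_q$ degenerates to $Z$.

**Step 5: continuity points.** By Baire's theorem, the lower semicontinuous function $\Theta$ is continuous on a dense $G_\delta$ set.

Suppose all fibres over an open set $U\subset Y^\circ$ are biholomorphic. Theorem 3(b) gives $\Theta(q')\ge\Theta(y)$ for every $q'\in U$ and every good $y\in U$. So $\Theta$ takes a single value at the good points of $U$, and this value is its minimum on $U$. Lower semicontinuity and Lemma 10 show that $\Theta$ is constant on $U$. ∎

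## 6. Proofs of Theorems 1 and 3(c)

**Theorem 1(a).** The fibre $F_q$ degenerates to the Kähler–Einstein variety $F_q^{\rm ps}$, whose entropy is $\log V-r$. Theorem 3(a),(b) gives
$$\Theta(q)=\log V-r=\max_Y\Theta.\tag{16}$$
A lower semicontinuous function is continuous at a maximum point. By Theorem 4, every blow-up at $q$ is $\mathbb C^m\times Z$ with $v(Z)=V$ and $\mathcal N(Z)=\log V-r$. Equality holds in (1), so $Z$ is Kähler–Einstein. By (15) and Lemma 9(b), $Z\cong F_q^{\rm ps}$. The flow of this soliton is $g_{\rm E}+(-t)g_{\rm KE}$.

**Theorem 1(b).** Suppose $F_q^{\rm ps}$ is smooth but the bound fails over every neighbourhood of $q$. Then there are points $x_i$ and scales $\tau_i\to0$ with $y_i=\Phi(x_i)\to q$ and $|\mathrm{Rm}_{g_{\tau_i}}|(x_i)\to\infty$.

By part (a), the blow-up along $(y_i,\tau_i)$ is a complete smooth manifold $M$. By (L3), the convergence is smooth on all compact subsets of $M$. Fix $p\in M$. By (∗) and (2), $x_i$ stays at bounded distance from $\psi_i(p)$. By completeness, $x_i$ lies in the image of a fixed compact set. The curvature is bounded there, which is a contradiction.

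Conversely, suppose the Type I bound holds over a neighbourhood of $q$. By (2), it holds on rescaled balls about $F_q$ whose radii tend to infinity. Noncollapsing and Hamilton's compactness theorem make the tangent flow smooth. By part (a) and (L1), $F_q^{\rm ps}$ is smooth.

**Theorem 1(c).** If $F_q^{\rm ps}$ is smooth, then so is $F_q$, and hence $q\in Y^\circ$. Apply (15) and Step 4 of §5.2 to an arbitrary sequence $(y_i,\tau_i)\to(q,0)$. Regular convergence of connected manifolds to a compact smooth manifold is smooth convergence modulo diffeomorphisms.

**Theorem 3(c).** One implication is (16). Conversely, suppose $q\in Y^\circ$ and $\Theta(q)=\log V-r$. Then $\Theta$ is continuous at $q$. By Theorem 4 and (1), $F_q$ degenerates to a Kähler–Einstein $\mathbb Q$-Fano variety. K-semistability is open in $\mathbb Q$-Gorenstein families [BLX], so $F_q$ is K-semistable. ∎
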